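# Korn and Poincaré inequalities modulo an infinite-dimensional kernel, with extension and truncation of constrained fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise the homogeneous constant-coefficient operators that satisfy Korn's inequality modulo their kernel on bounded Lipschitz domains. They are exactly those with an annihilator of complex constant rank. The weaker Poincaré inequality asked for by Irving, Li and Raiţă holds for all constant rank operators in the plane, and fails for elliptic operators in every higher dimension. The same tools prove the extension conjecture of Gmeineder and Schiffer, with a converse, and the truncation conjecture of Behn, Gmeineder and Schiffer, under a weaker hypothesis than conjectured.

## 1. Introduction

Let $n\ge2$. Let $A=A(\partial)$ be a nonzero $M\times N$ matrix of real homogeneous polynomials of degree $k\geq1$, and put $r=\max_{\zeta\in\mathbb C^n}\operatorname{rank}A(\zeta)$. The operator has *constant rank* if $\operatorname{rank}A=r$ on $\mathbb R^n\setminus\{0\}$. It has *complex constant rank* if this holds on $\mathbb C^n\setminus\{0\}$.

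An *annihilator* of $A$ is a homogeneous operator $Q$ with $\ker Q(\xi)=\operatorname{im}A(\xi)$ for all real $\xi\ne0$. We allow $Q$ to be zero or of order zero.

The space $W^{-s,p}(U)$ consists of the sums $\sum_{|\beta|\le s}\partial^\beta f_\beta$ with $f_\beta\in L^p(U)$, with the quotient norm. Balls are written $\mathbb B(x,t)$, and $\mathbb B$ is the unit ball. For $s\in\{0,\dots,k\}$ we study

$$\inf_{Av=0\text{ in }\Omega}\|u-v\|_{W^{k-s,p}(\Omega)}\le C\|Au\|_{W^{-s,p}(\Omega)},\tag{K}$$

where $v$ ranges over distributions. For $s=0$ this is Korn's inequality. For $s=k$ it is the Fonseca–Müller estimate.

### Previous results

**Inequalities.** On $\mathbb R^n$, the homogeneous version of (K) is equivalent to constant rank [FM, GR]. On bounded Lipschitz domains, Korn's inequality is known for:

- operators with finite-dimensional kernel (Smith [Sm]);
- operators for which $\operatorname{im}A(\xi)$ is independent of $\xi\neq0$ (Arroyo-Rabasa [AR]);
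- the de Rham complex and complexes derived from it [CM, AH].

Under complex constant rank there are also a planar Poincaré lemma [GS1] and estimates of one operator by another [S2]. Arroyo-Rabasa asks whether constant rank suffices for (K).

In 2026, Irving, Li and Raiţă [ILR] proved interior estimates. As an open problem they asked whether every constant rank operator satisfies

$$\inf_{Av=0}\|D^j(u-v)\|_{L^p(\mathbb B)}\le C\|Au\|_{L^p(\mathbb B)},\qquad u\in C^\infty(\overline{\mathbb B}),\tag{P}$$

for $1\le j\le k-1$ and $1\le p\le\infty$. They note that the variant $j=k$ is also open, even for elliptic operators.

**Extension.** Extension operators that preserve a constraint are known for the divergence and for differential forms [KMPT, GS2, L]. The endpoints $p=1,\infty$ are due to Gmeineder and Schiffer, who conjecture that $L^1$ extension is possible for every operator of complex constant rank [GS2, §9].

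**Truncation.** Truncations from $L^1$ to $L^\infty$ that preserve a constraint are known for gradients [Z], closed forms [S1] and divergence-free symmetric $3\times3$ fields [BGS]; see also the list in [S3]. They are conjectured to exist under complex constant rank [BGS, §6].

### New results

Choose $r$ columns of $A(\zeta)$ that are independent over $\mathbb R(\zeta)$. Divide their wedge product by the greatest common divisor of its entries. This gives a homogeneous polynomial map
$$P:\mathbb C^n\to\Lambda^r\mathbb C^M$$
with coprime entries.

**Theorem A (Korn).** Fix $1<p<\infty$ and $s\in\{0,\dots,k\}$. The following are equivalent.

1. On every bounded Lipschitz domain, (K) holds for all $u\in L^p$ with $Au\in W^{-s,p}$.
2. On some bounded $C^1$ domain, (K) holds for all $u\in C^\infty(\overline\Omega)$.
3. $A$ has constant rank, and $P$ has no zero in $\mathbb C^n\setminus\{0\}$.
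4. $A$ has an annihilator $Q$ of complex constant rank.

In this case, on every bounded Lipschitz domain, (K) is realised by a bounded linear projection of $W^{k-s,p}(\Omega)$ onto $\ker A$. Moreover, $A(W^{k-s,p}(\Omega))$ is closed and has finite codimension in $\ker Q\subset W^{-s,p}(\Omega)$.

Every operator of complex constant rank satisfies (3), by Lemma 1 below. So does every constant rank operator when $n=2$, because coprime binary forms have no common nontrivial zero.

**Theorem B (Poincaré).**

(a) Suppose $A$ satisfies (3), $\Omega$ is a bounded Lipschitz domain and $1\le p\le\infty$. Then
$$\inf_{Av=0}\|u-v\|_{W^{k-1,p}(\Omega)}\le C\|Au\|_{L^p(\Omega)}$$
for all $u\in W^{k-1,p}(\Omega)$ with $Au\in L^p(\Omega)$.

(b) For every $n\ge3$ and $k\ge1$ there are an elliptic operator $A$ of order $k$ and smooth fields $u^\lambda$ such that, for every $j\geq0$,
$$\frac{\inf_{Av=0}\|D^j(u^\lambda-v)\|_{L^1(\mathbb B)}}{\|Au^\lambda\|_{L^\infty(\mathbb B)}}\to\infty\qquad(\lambda\to\infty).$$

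Thus the answer to (P) is yes for $n=2$ and no for $n\ge3$, for all $j$ and $p$. We do not classify the individual operators that satisfy (P) when $n\geq 3$.

**Theorem C (extension).**

(a) Let $A$ have complex constant rank and let $\Omega$ be a bounded Lipschitz domain. There are an open set $\Omega'\supset\overline\Omega$ and a linear extension operator $E$, bounded from $L^p(\Omega)$ to $L^p(\Omega')$ for all $1\le p\le\infty$, such that $Au=0$ in $\Omega$ implies $AEu=0$ in $\Omega'$.

(b) Conversely, let $A$ have constant rank. If such an operator exists for one bounded $C^1$ domain and one $p\in(1,\infty)$, then $A$ has complex constant rank.

**Theorem D (truncation).** Let $A$ have constant rank, over $\mathbb R$ only, and let $1\le p<\infty$. For every $u\in L^p$ with $Au=0$ on $\mathbb R^n$ or $\mathbb T^n$, and every $\lambda>0$, there is $v$ with
$$Av=0,\qquad\|v\|_\infty\le C\lambda,\qquad \lambda^p|\{u\ne v\}|+\|u-v\|_p^p\le C\int_{\{|u|>\lambda\}}|u|^p .$$
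Here $C=C(A,p)$.

### Method

Our approach resembles an argument of Bauer, Neff, Pauly and Starke [BNPS]. To bound $\operatorname{Curl}T$ by $\operatorname{dev}\operatorname{Curl}T$, they discard $T$ and use only the compatibility condition $\operatorname{Div}\operatorname{Curl}T=0$. They exploit this condition through a divergence potential and closed range duality.

We likewise discard $u$, use only $Q(Au)=0$, and treat $Q$ with a divergence potential of high order. The dual form of the inequality then gives necessity.

We also use Smith's cone kernels and his Nullstellensatz argument [Sm, GS1], a variant of Raiţă's potentials [R], patching modulo compact operators as in [CM], and a dyadic construction in the spirit of Rychkov [Ry].

## 2. Preliminaries

**Lemma 1.** If $\operatorname{rank}A(\zeta)=r$, then $P(\zeta)$ is the wedge product of a basis of $\operatorname{im}A(\zeta)$. In particular $P(\zeta)\neq 0$. Moreover, (3) implies (4).

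*Proof.* The column space of $A$ over $\mathbb R(\zeta)$ has dimension $r$. Hence the wedge product of any $r$ columns is a rational multiple of $P$. The multiplier is a polynomial because the entries of $P$ are coprime. This proves the first claim.

Points of rank $r$ are dense and decomposable $r$-vectors form a closed set. So $P(\zeta)$ is decomposable for every $\zeta$. Under (3), the map $Q(\zeta)w=P(\zeta)\wedge w$ therefore has an $r$-dimensional kernel for every complex $\zeta\ne0$. For real $\zeta\ne0$ this kernel is $\operatorname{im}A(\zeta)$. ∎

**Lemma 2.** Let $a$ be a real homogeneous polynomial of degree $m$ in the ideal generated by the $r\times r$ minors of $A$. There are homogeneous polynomial matrices $B$ and $L$, of degrees $m$ and $m-k$, with
$$a\,\mathrm{Id}=B+LA,\qquad AB=0,\qquad ALA=aA.\tag{2.1}$$

*Proof.* Let $\mu=\det A_{IJ}$ be a nonzero $r\times r$ minor. Over $\mathbb R(\zeta)$ we have $A=A_{\cdot J}A_{IJ}^{-1}A_{I\cdot}$. Let $L_\mu$ be the $N\times M$ matrix with $J\times I$ block $\operatorname{adj}A_{IJ}$ and zeros elsewhere. Then $AL_\mu A=\mu A$. Write $a=\sum c_\mu\mu$ with real homogeneous $c_\mu$, and set $L=\sum c_\mu L_\mu$ and $B=a\,\mathrm{Id}-LA$. ∎

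The lemma also applies to operators of order zero. For the zero operator, any $a$ is allowed and $L=0$.

We use the following standard facts ([H, Theorem 7.1.20] and the Calderón–Zygmund theorem [St]). An elliptic homogeneous scalar operator of order $m\geq1$ has a fundamental solution $G$, smooth off the origin, with these properties:

- **(F1)** For $|\beta|\le m-1$, the distribution $\partial^\beta G$ is a function bounded by $C|x|^{1-n}$ on bounded sets.
- **(F2)** For $1<p<\infty$ and integers $s\geq0$, convolution with $G$ maps $W^{-s,p}_{\rm comp}$ continuously to $W^{m-s,p}_{\rm loc}$.

Both properties also hold for every function that is smooth off the origin and homogeneous of degree $m-n$.

Fix $\kappa\in C_c^\infty(\mathbb B)$ with $\kappa=1$ on $\mathbb B(0,1/2)$.

**Notation for constant rank operators.** If $A$ has constant rank, then $a=\sum_\mu\mu^2$ is elliptic, of degree $m_0=2rk$. Let $B,L$ be given by Lemma 2 and let $G$ be the fundamental solution of $a(\partial)$. Put
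$$g=\kappa G,\qquad\sigma=\delta-a(\partial)g\in C_c^\infty(\mathbb B),\qquad g_t=t^{m_0-n}g(\cdot/t),\qquad \sigma_t=t^{-n}\sigma(\cdot/t).$$
If $Au=0$ on an open set, then (2.1) gives
$$u=\sigma_t*u+B(g_t*u)\tag{2.2}$$
at distance greater than $t$ from its complement.

**Lemma 3.** Let $\mathcal A:X\to Z$ and $T:Z\to X$ be bounded operators between Banach spaces, with $\mathcal AT=I-K$ and $K$ compact. Then $\mathcal A(X)$ is closed and has finite codimension, and $\mathcal A:X\to\mathcal A(X)$ has a bounded linear right inverse.

*Proof.* The operator $I-K$ is Fredholm. Its range $Z_0\subset\mathcal A(X)$ is closed and has finite codimension, and $I-K$ has a bounded right inverse on $Z_0$. Composing with $T$ gives a right inverse of $\mathcal A$ on $Z_0$. Now $\mathcal A(X)=Z_0\oplus Z_1$ with $\dim Z_1<\infty$. Extend the right inverse by choosing preimages of a basis of $Z_1$. ∎

## 3. Divergence potentials on a Lipschitz domain

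In this section $Q$ has complex constant rank and $\Omega$ is a bounded Lipschitz domain.

The minors of $Q$ of size equal to its rank have no common zero outside the origin. By the Nullstellensatz, their ideal contains all monomials of some degree $m\ge\max(k,\operatorname{ord}Q)$. Lemma 2 gives
$$\partial^\alpha\mathrm{Id}=B_\alpha+L_\alpha Q,\qquad QB_\alpha=0,\qquad QL_\alpha Q=\partial^\alpha Q\qquad(|\alpha|=m).\tag{3.1}$$

**Geometry.** Choose finitely many open sets $U_\nu$ covering $\overline\Omega$, open cones $\Gamma_\nu$ and $t_*>0$ such that $y-z\in\Omega$ whenever $y\in\overline\Omega\cap U_\nu$, $z\in\Gamma_\nu$ and $|z|<t_*$. Choose $\chi_\nu\in C_c^\infty(U_\nu)$ with $\sum\chi_\nu=1$ near $\overline\Omega$.

Let $\omega_\nu\in C^\infty(S^{n-1})$ have integral one and support in $\Gamma_\nu$. Let $\Sigma_\nu$ be the closed cone over its support. Choose $c\in(0,1/4)$ with $\mathbb B(z,3c)\subset\Gamma_\nu$ for all $z\in\Sigma_\nu$ with $|z|\ge1/4$.

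Put $d=\operatorname{dist}(\cdot,\Omega)$. For all small $t$, all $x\in\operatorname{supp}\chi_\nu$ with $d(x)\le2ct$, and all $z\in\Sigma_\nu$ with $|z|\le t$, we have:

- **(G1)** $d(x-z)\le d(x)$, and $x-z\in\Omega$ if $x\in\Omega$;
- **(G2)** if $|z|\ge t/4$, then $\mathbb B(x-z,ct)\subset\Omega$.

Both follow by applying the cone condition at a point of $\overline\Omega$ nearest to $x$. Fix such a $t$, so small that $\sum\chi_\nu=1$ on $\Omega'=\{d<ct\}$.

**Kernels.** Set
$$H_\alpha^\nu(x)=\frac m{\alpha!}\,\frac{x^\alpha}{|x|^{n}}\,\omega_\nu\Big(\frac x{|x|}\Big),\qquad|\alpha|=m.$$
Average the identity
$$\varphi(0)=\frac{(-1)^m}{(m-1)!}\int_0^\infty \varrho^{m-1}\partial_\varrho^m[\varphi(\varrho\theta)]\,d\varrho$$
against $\omega_\nu(\theta)$. This gives $\sum_\alpha\partial^\alpha H^\nu_\alpha=\delta$. Define
$$h^\nu_{\alpha,t}=\kappa(\cdot/t)H^\nu_\alpha,\qquad\rho^\nu_t=\delta-\sum_\alpha\partial^\alpha h^\nu_{\alpha,t}.$$
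Then $\rho_t^\nu=t^{-n}\rho^\nu_1(\cdot/t)$ is smooth, has integral one, and is supported in $\Sigma_\nu\cap\{t/2\le|z|\le t\}$. Also
$$\|\partial^\beta h^\nu_{\alpha,t}\|_{L^1}\le Ct^{m-|\beta|}\qquad(|\beta|\le m-1).\tag{3.2}$$

Put
$$Rf=\sum_\nu\chi_\nu(\rho_t^\nu*f),\qquad K_1f=-\sum_{\nu,\alpha}[B_\alpha,\chi_\nu](h^\nu_{\alpha,t}*f),\qquad K=R+K_1.$$
By (G1), these operators act on distributions on $\Omega$ and on $\Omega'$, and they commute with restriction. By (G2), $Rf$ on $\Omega'$ depends only on $f|_\Omega$.

Since $f-Rf=\sum\chi_\nu\partial^\alpha(h^\nu_{\alpha,t}*f)$, formula (3.1) gives, on either domain,
$$f-Kf=\sum_{\nu,\alpha}B_\alpha\big(\chi_\nu\,(h^\nu_{\alpha,t}*f)\big)+\sum_{\nu,\alpha}\chi_\nu L_\alpha(h^\nu_{\alpha,t}*Qf).\tag{3.3}$$

The commutators have order at most $m-1$. Thus $K$ is a finite sum of convolutions with $L^1$ kernels, multiplied by smooth functions. Approximating these kernels in $L^1$ by smooth ones shows that $K$ is compact on $W^{-s,p}(\Omega)$ for $s\ge0$ and $1\le p\le\infty$. By (F2),
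$$K:W^{-s,p}(\Omega)\to W^{1-s,p}(\Omega)\quad\text{is bounded for }1<p<\infty.\tag{3.4}$$

**Proposition 4.** Let $Y=W^{-s,p}$, where either $1<p<\infty$ and $1\le s\le k$, or $1\le p\le\infty$ and $s=0$. There is a bounded linear map $F:Y(\Omega)\to Y(\mathbb R^n)$, with values supported in a fixed ball, such that $Qf=0$ in $\Omega$ implies
$$QFf=0\ \text{ in }\mathbb R^n,\qquad Ff=f-Kf\ \text{ in }\Omega.$$
For $s=0$, the map $F$ is independent of $p$, and the second identity holds for all $f$.

*Proof.* For $s\ge1$, let $\mathcal E$ be Stein's extension operator on $W^{m-s,p}(\Omega)$ [St], followed by a cutoff. Set
$$Ff=\sum_{\nu,\alpha} B_\alpha\mathcal E\big(\chi_\nu(h^\nu_{\alpha,t}*f)\big).$$
The claims follow from (F2), (3.1) and (3.3).

Now let $s=0$, and extend $f$ by zero. Put $t_j=2^{-j}t$. Choose cutoffs $\eta_j$ that equal one on $\{d\le ct_j/2\}$, are supported in $\{d<ct_j\}$, and satisfy $|\partial^\gamma\eta_j|\le C_\gamma t_j^{-|\gamma|}$. Set
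$$f_j^\nu=\rho^\nu_{t_j}*f,\qquad\theta^\nu_{\alpha,j}=h^\nu_{\alpha,t_j}-h^\nu_{\alpha,t_{j+1}}.$$
The kernel $\theta^\nu_{\alpha,j}$ is supported in $\Sigma_\nu\cap\{t_j/4\le|z|\le t_j\}$ and satisfies $|\partial^\beta\theta^\nu_{\alpha,j}|\le Ct_j^{m-n-|\beta|}$. Also $\sum_\alpha\partial^\alpha\theta^\nu_{\alpha,j}*f=f^\nu_{j+1}-f^\nu_j$. Define
$$F_J=\sum_{0\le j<J}\sum_\nu\Big(\chi_\nu\eta_j(f^\nu_{j+1}-f^\nu_j)+\sum_\alpha[B_\alpha,\chi_\nu\eta_j](\theta^\nu_{\alpha,j}*f)\Big).$$

*The constraint.* If $Qf=0$ in $\Omega$, then $Q(\theta^\nu_{\alpha,j}*f)=0$ near $\operatorname{supp}(\chi_\nu\eta_j)$, by (G2). By (3.1),
$$F_J=\sum_{j,\nu,\alpha} B_\alpha\big(\chi_\nu\eta_j(\theta^\nu_{\alpha,j}*f)\big),$$
so $QF_J=0$ on $\mathbb R^n$.

*Inside $\Omega$.* Here all $\eta_j$ equal one and the sum telescopes. By (3.2), $F_J\to f-Kf$ in $L^1(\Omega)$.

*Outside $\Omega$.* Summation by parts gives
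$$\sum_{j<J}\eta_j(f^\nu_{j+1}-f^\nu_j)=\eta_{J-1}f^\nu_J-\eta_0f^\nu_0+\sum_{1\le j<J}(\eta_{j-1}-\eta_j)f_j^\nu.$$
The first term tends to zero in $L^1(\mathbb R^n\setminus\Omega)$, because $f^\nu_J\to f$ in $L^1(\mathbb R^n)$. The second has $L^p$ norm at most $C\|f\|_p$.

Expand the commutators by the Leibniz rule. A term with no derivative on $\eta_j$ has at most $m-1$ derivatives on $\theta^\nu_{\alpha,j}$. Its $L^p$ norm is at most $Ct_j\|f\|_p$, which is summable.

The remaining commutator terms, and the terms $\chi_\nu(\eta_{j-1}-\eta_j)f^\nu_j$, are supported in $D_j=\{ct_j/2\le d\le2ct_j\}$. By (G2) they are bounded by
$$b_j(x)=C\,\mathbf 1_{D_j}(x)\,t_j^{-n}\int_{\mathbb B(x,t_j)\cap\Lambda_j}|f|,\qquad\Lambda_j=\{y\in\Omega:ct_j\le\operatorname{dist}(y,\partial\Omega)\le t_j\}.$$
We have $\|b_j\|_p\le C\|f\|_{L^p(\Lambda_j)}$. Both families $(D_j)$ and $(\Lambda_j)$ have bounded overlap. Hence $\|\sum b_j\|_p\le C\|f\|_p$ for $1\le p\le\infty$.

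Thus $F_J$ converges in $L^1(\mathbb R^n)$, and its limit $Ff$ has all the stated properties. ∎

## 4. Sufficiency in Theorem A, and Theorem B(a)

Assume (4). Then $A$ has constant rank, so $a,L,G$ from Section 2 are defined. Let $Y$ be as in Proposition 4 and put $Z=\{f\in Y(\Omega):Qf=0\}$.

For $f\in Z$ and real $\xi\ne0$, the vector $\widehat{Ff}(\xi)$ lies in $\ker Q(i\xi)=\operatorname{im}A(i\xi)$. Since $ALA=aA$, it follows that $AL\,Ff=a(\partial)Ff$. Therefore
$$Tf:=L(G*Ff)|_\Omega\quad\text{satisfies}\quad ATf=Ff|_\Omega=f-Kf.\tag{4.1}$$
In particular $K$ maps $Z$ into $Z$.

**Proof of (4)⇒(1) and of the last assertions of Theorem A.** By (F2), $T$ maps $Z$ boundedly into $X=W^{k-s,p}(\Omega)$. By Lemma 3, $A(X)$ is closed, has finite codimension in $Z$, and there is a bounded right inverse $T':A(X)\to X$. Then $I-T'A$ is the required projection.

It remains to consider $u\in L^p(\Omega)$ with $f=Au\in W^{-s,p}(\Omega)$. Clearly $f\in Z$, and we claim that $f\in A(X)$.

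By (4.1), $K$ preserves $A(X)$. Choose $u_j\in C^\infty(\overline\Omega)$ with $u_j\to u$ in $L^p$. Then $Au_j\to f$ in $W^{-k,p}$, so $K^kAu_j\to K^kf$ in $L^p$ by (3.4). Since $A(X)$ is closed, $K^kf\in A(X)$. Also $f-K^kf\in(I-K)Z\subset A(X)$. This proves the claim, and $v=u-T'f$ gives (K). ∎

**Proof of Theorem B(a).** By Lemma 1, (4) holds. Take $Y=L^p$ and
$$X=\{w\in W^{k-1,p}(\Omega):Aw\in L^p(\Omega)\}$$
with the graph norm. By (F1), Young's inequality and (4.1), $T:Z\to X$ is bounded for $1\le p\le\infty$. Lemma 3 gives a bounded right inverse $T'$ on $A(X)$. Take $v=u-T'Au$. ∎

## 5. Necessity in Theorem A

Assume (2). We prove (3). By splitting into real and imaginary parts we may use complex fields. The dot product is bilinear, $p'$ is the conjugate exponent, and $A^t=A(-\partial)^T$.

**Step 1: a dual inequality on half-spaces.** Let $u\in C_c^\infty(\mathbb R^n)$ and let $e$ be a unit vector. Applying (K) to $\partial_e^su$ gives $w$ with
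$$Aw=\partial_e^sAu\ \text{ in }\Omega,\qquad\|w\|_{W^{k-s,p}(\Omega)}\le C\|Au\|_{L^p(\Omega)}.$$
For $\Phi\in C_c^\infty(\Omega)$ we have $\int\Phi\cdot\partial_e^kAu=\int A^t\Phi\cdot\partial_e^{k-s}w$. Hence
$$\Big|\int\Phi\cdot\partial_e^kAu\Big|\le C\|A^t\Phi\|_{L^{p'}(\Omega)}\|Au\|_{L^p(\Omega)}.\tag{5.1}$$
The constant in (5.1) is unchanged by translations and dilations of $\Omega$.

Given a unit vector $\nu$, let $x_0$ minimise $x\cdot\nu$ on $\overline\Omega$. The domains $\lambda(\Omega-x_0)$ lie in $\mathbb H=\{x\cdot\nu>0\}$. Since $\partial\Omega$ is $C^1$, they contain any given compact subset of $\mathbb H$ for large $\lambda$. So (5.1) holds with $\Omega$ replaced by any such half-space $\mathbb H$.

**Step 2: constant rank.** Fix a real nonzero $\eta\in C_c^\infty(\mathbb H)$. For $|\xi|=1$ take
$$e=\xi,\qquad\Phi=\eta(\varepsilon x)e^{-i\xi\cdot x}b,\qquad u=\eta(\varepsilon x)e^{i\xi\cdot x}v.$$
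Multiply (5.1) by $\varepsilon^n$ and let $\varepsilon\to0$. This gives
$$|b\cdot A(\xi)v|\le C|A(\xi)^Tb|\,|A(\xi)v|.$$
Taking singular vectors shows that every nonzero singular value of $A(\xi)$ is at least $1/C$. Singular values are continuous and the sphere is connected, so the rank is constant. It equals $r$ because a nonzero minor cannot vanish on all of $\mathbb R^n$.

**Step 3: reduction to the half-line.** Suppose $P(\zeta_0)=0$ with $\zeta_0\ne0$. By Step 2 and Lemma 1, $\zeta_0$ is not a complex multiple of a real vector. So $\operatorname{Re}\zeta_0$ and $\operatorname{Im}\zeta_0$ are independent, and after a rotation
$$\zeta_0=(i\xi_0,\tau_0),\qquad\xi_0\in\mathbb R^{n-1}\setminus\{0\},\qquad\operatorname{Re}\tau_0<0.$$

Write $x=(x',t)$ and $\mathbb H=\{t>0\}$. For $\xi\in\mathbb R^{n-1}\setminus\{0\}$ and a fixed real nonzero $\eta\in C_c^\infty(\mathbb R^{n-1})$, take
$$e=(\xi/|\xi|,0),\qquad\Phi=\eta(\varepsilon x')e^{-i\xi\cdot x'}\varphi(t),\qquad u=\eta(\varepsilon x')e^{i\xi\cdot x'}y(t).$$
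Multiply (5.1) by $\varepsilon^{n-1}$ and let $\varepsilon\to0$:
$$|\xi|^k\Big|\int_0^\infty\varphi\cdot A(i\xi,\partial_t)y\,dt\Big|\le C\|A(i\xi,-\partial_t)^T\varphi\|_{L^{p'}(0,\infty)}\|A(i\xi,\partial_t)y\|_{L^p(0,\infty)}.\tag{5.2}$$
By density, this holds for all $\varphi\in W_0^{k,p'}(0,\infty)$ and $y\in W^{k,p}(0,\infty)$.

**Step 4: control of the image near $\zeta_0$.** By the Smith normal form over $\mathbb C[\tau]$, there is a polynomial matrix $U(\tau)$, invertible for every $\tau$, such that the last $M-r$ rows of $U(\tau)A(i\xi_0,\tau)$ vanish. Let $q(\tau)$ be one of the last $M-r$ rows of $U(\tau)$. For $\ell\ge k+\deg q$ put
$$\varphi=q(-\partial_t)\big(t^\ell e^{-t}/\ell!\big).$$
Then $\varphi\in W^{k,p'}_0(0,\infty)$ and $A(i\xi_0,-\partial_t)^T\varphi=0$. Hence $\|A(i\xi,-\partial_t)^T\varphi\|_{p'}\le C|\xi-\xi_0|$ for $\xi$ near $\xi_0$. Integration by parts gives
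$$\int_0^\infty\varphi\, e^{\tau t}\,dt=(1-\tau)^{-\ell-1}q(\tau)\qquad(\operatorname{Re}\tau<0).$$

Let $\mathcal N$ be a small neighbourhood of $\zeta_0$ in $i\mathbb R^{n-1}\times\mathbb C$. Taking $y=e^{\tau t}v$ in (5.2) yields
$$|q(\tau)\cdot w|\le C|\xi-\xi_0|\,|w|\qquad\text{for }\zeta=(i\xi,\tau)\in\mathcal N,\ w\in\operatorname{im}A(\zeta).$$
Consequently $|q(\tau_0)\cdot w|\le C|\zeta-\zeta_0||w|$.

Let $\pi:\mathbb C^M\to\mathbb C^r$ consist of the first $r$ rows of $U(\tau_0)$. Since $U(\tau_0)$ is invertible, after shrinking $\mathcal N$ we obtain
$$|w|\le C|\pi w|\qquad\text{for }\zeta\in\mathcal N,\ w\in\operatorname{im}A(\zeta).$$

Define the scalar polynomial $P_0=(\Lambda^r\pi)P$. At a point $\zeta\in\mathcal N$ of rank $r$, the space $\operatorname{im}A(\zeta)$ has a basis $w_1,\dots,w_r$ with $|w_j|\le C$ that $\pi$ maps to the standard basis. By Lemma 1, $P(\zeta)=P_0(\zeta)\,w_1\wedge\dots\wedge w_r$. Points of rank $r$ are dense in $\mathcal N$, because a nonzero polynomial cannot vanish on an open subset of $i\mathbb R^{n-1}\times\mathbb C$. Therefore
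$$|P|\le C|P_0|\quad\text{on }\mathcal N.\tag{5.3}$$

**Step 5: contradiction.** We have $P(i\xi_0,0)\ne0$ by Step 2 and Lemma 1. So $P(i\xi_0,\cdot)\not\equiv0$, and (5.3) gives $P_0(i\xi_0,\cdot)\not\equiv0$. The latter polynomial vanishes at $\tau_0$. By Rouché's theorem, $P_0(i\xi,\cdot)$ has a zero near $\tau_0$ for every real $\xi$ near $\xi_0$. By (5.3), all entries of $P$ vanish there.

The entries of $P$ are coprime over $\mathbb R$, hence over $\mathbb C$. By Gauss's lemma they are coprime in $\mathbb C(\zeta')[\tau]$, where $\zeta=(\zeta',\tau)$. Clearing denominators in Bézout's identity gives a nonzero polynomial $b(\zeta')$ in the ideal that they generate. But then $b(i\xi)=0$ for all real $\xi$ near $\xi_0$, which is impossible.

This proves (2)⇒(3). Since (1)⇒(2) is trivial, Theorem A follows from Lemma 1 and Section 4. ∎

## 6. Proof of Theorem B(b)

The example uses a chain of equations to amplify the loss of half a derivative familiar from the $\bar\partial$-problem on the ball.

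Put $l=n+2k+4$. For $u=(u_1,\dots,u_l)$ with values in $\mathbb C^l\cong\mathbb R^{2l}$, and with $u_{l+1}=0$, let $A_1u$ have the components
$$(\partial_1+i\partial_2)u_a,\qquad\partial_3u_a-\partial_1u_{a+1},\qquad\partial_bu_a\qquad(1\le a\le l,\ 4\le b\le n).$$
This operator is elliptic. If $\xi$ is not parallel to $e_3$, the first or third group of components is injective. Otherwise the second group is. So $A=D^{k-1}A_1$ is elliptic of order $k$.

The telescoping identity
$$\partial_3^lv_1=\sum_{a=1}^l\partial_3^{l-a}\partial_1^{a-1}(\partial_3v_a-\partial_1v_{a+1})$$
and $l\ge k$ show that $Av=0$ implies $\partial_3^lv_1=0$.

Let
$$\mathsf e_\lambda=e^{\lambda(x_1-1+ix_2)},\qquad u^\lambda_a=\lambda^{l-a}\frac{x_3^{\,l-a+1}}{(l-a+1)!}\,\mathsf e_\lambda\qquad(1\le a\le l).$$
The only nonzero component of $A_1u^\lambda$ is $\partial_3u_l^\lambda=\mathsf e_\lambda$. Hence $\|Au^\lambda\|_{L^\infty(\mathbb B)}\le C\lambda^{k-1}$.

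Write $x''=(x_3,\dots,x_n)$. Take a nonzero test function $\psi_0\ge0$ supported in $\{-2<y_1<-1,\ |y_2|<1,\ |y''|<1\}$, and put
$$\psi(x)=\psi_0\big(\lambda(x_1-1),\lambda x_2,\lambda^{1/2}x''\big).$$
For $\lambda>2$ its support lies in $\mathbb B$, because $(1-\lambda^{-1})^2+\lambda^{-2}+\lambda^{-1}<1$. Since $\cos y_2>0$ on the support of $\psi_0$, we have $|\int\mathsf e_\lambda\psi|=c\lambda^{-1-n/2}$ with $c>0$.

For every distribution $v$ with $Av=0$ in $\mathbb B$,
$$\big|\langle\partial_1^j(u^\lambda_1-v_1),\partial_3^l\psi\rangle\big|=\lambda^{l-1+j}\Big|\int\mathsf e_\lambda\psi\Big|=c\lambda^{l+j-2-n/2}.$$
Since $\|\partial_3^l\psi\|_\infty\le C\lambda^{l/2}$, we obtain
$$\|D^j(u^\lambda-v)\|_{L^1(\mathbb B)}\ge c'\lambda^{j+(l-n)/2-2}=c'\lambda^{k+j}.$$
The quotient in Theorem B(b) is therefore at least a constant times $\lambda^{j+1}$. ∎

## 7. Proof of Theorem C

**(a)** Apply Section 3 with $Q=A$. Define also
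$$K_2f=\sum_{\nu,\alpha}[A,\chi_\nu]L_\alpha(h^\nu_{\alpha,t}*f).$$
The operators $[A,\chi_\nu]L_\alpha$ and $[B_\alpha,\chi_\nu]$ have order at most $m-1$, and their coefficients are smooth and independent of $t$. By (3.2), the norm of $K_1$ on $L^p(\Omega)$ and on $L^p(\Omega')$ is at most $Ct$. So is the norm of $K_2$ on $W^{-k,p}(\Omega')$. Here $C$ is independent of $t$ and $p$. Fix $t$ with $Ct<1/2$, and set
$$Eu=(I-K_1)^{-1}(Fu+Ru)\in L^p(\Omega').$$
This operator is bounded for $1\le p\le\infty$.

On $\Omega$ we have $Fu+Ru=(I-K_1)u$. Since $K_1$ commutes with restriction, $Eu=u$ on $\Omega$. Hence $REu=Ru$, and so $(I-K)Eu=Fu$ on $\Omega'$.

Now let $Au=0$ in $\Omega$, and put $f=AEu\in W^{-k,p}(\Omega')$. Apply $A$ to (3.3), written for $Eu$. Using $AB_\alpha=0$ and $AL_\alpha A=\partial^\alpha A$, we get
$$0=AFu=\sum_{\nu,\alpha}\chi_\nu\partial^\alpha(h^\nu_{\alpha,t}*f)+K_2f=f-Rf+K_2f.$$
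Since $f=0$ on $\Omega$, we have $Rf=0$. Thus $(I+K_2)f=0$, and so $f=0$.

**(b)** Take $t<\operatorname{dist}(\Omega,\mathbb R^n\setminus\Omega')$. For $u\in Z=\{u\in L^p(\Omega):Au=0\}$, formula (2.2) gives
$$u=\sigma_t*Eu+B(g_t*Eu)\quad\text{in }\Omega.\tag{7.1}$$
The first term is a compact operator of $u$. By (F2), Lemma 3 applies to $B:W^{m_0,p}(\Omega)\to Z$. So $B$ satisfies condition (2) of Theorem A with $s=0$.

By (2.1), $\operatorname{im}B(\xi)=\ker A(\xi)$ for real $\xi\neq0$. Hence there is a homogeneous operator $Q$ with $QB=0$ and $\dim\ker Q(\zeta)=N-r$ for all complex $\zeta\ne0$. (If $B=0$, take $Q=\mathrm{Id}$.)

By (7.1), $Qu=Q(\sigma_t*Eu)$. Therefore $\|DQu\|_{L^p(\Omega)}\le C\|u\|_{L^p(\Omega)}$ for $u\in Z$. Given $\zeta\neq0$ and $v\in\ker A(\zeta)$, apply this to $u=e^{\lambda\zeta\cdot x}v$ and let $\lambda\to\infty$. It follows that $Q(\zeta)v=0$. So $\dim\ker A(\zeta)\le N-r$, which means $\operatorname{rank}A(\zeta)=r$. ∎

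## 8. Proof of Theorem D

On $\mathbb T^n$ we regard fields as periodic and take norms and measures over one period cell. The construction below preserves periodicity.

Let $\mathcal M$ be the centred maximal operator and let $O=\{\mathcal Mu>2\lambda\}$. This set is open, $|u|\le2\lambda$ a.e. outside it, and the weak type inequality gives
$$|O|\le C\lambda^{-1}\int_{\{|u|>\lambda\}}|u|\le C\lambda^{-p}\int_{\{|u|>\lambda\}}|u|^p.\tag{8.1}$$
In particular $u\in L^1(O)$.

It suffices to find $v$ with $Av=0$, with $v=u$ off $O$, and with $|v|\le C\lambda$ on $O$. Indeed, then
$$\|u-v\|_p^p\le C\int_{\{|u|>\lambda\}}|u|^p+C\lambda^p|O|,$$
and (8.1) applies. If $O$ is the whole torus, take $v=0$. Otherwise let $d=\operatorname{dist}(\cdot,\mathbb R^n\setminus O)$.

**One smoothing step.** For $j\in\mathbb Z$, let $\psi_j$ be the mollification of $\mathbf 1_{\{d>2^{-j}\}}$ at radius $2^{-j}/4$, and put $\phi_j=\psi_{j+1}-\psi_j$. Then
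$$\sum_j\phi_j=\mathbf 1_O,\qquad\operatorname{supp}\phi_j\subset\{\tfrac38\,2^{-j}\le d\le\tfrac54\,2^{-j}\},\qquad|\partial^\gamma\phi_j|\le C_\gamma2^{j|\gamma|}.$$
Let $\varepsilon=1/(10(n+1))$ and $t_j=\varepsilon2^{-j}$. For $w\in L^1_{\rm loc}(\mathbb R^n)\cap L^1(O)$ with $Aw=0$, define
$$Sw=w-\sum_jB\big(\phi_j\,(g_{t_j}*w)\big).$$
By (2.2), the $j$-th summand equals
$$\phi_jw-\phi_j(\sigma_{t_j}*w)+[B,\phi_j](g_{t_j}*w).$$

Put $J_t(y)=t^{-1}|y|^{1-n}\mathbf 1_{\{|y|<t\}}$, whose $L^1$ norm is independent of $t$. By (F1), $|\partial^\beta g_t|\le Ct^{m_0-|\beta|}J_t$ for $|\beta|\le m_0-1$. Also $|\sigma_t|\le CJ_t$. Hence
$$|\phi_j(\sigma_{t_j}*w)|+|[B,\phi_j](g_{t_j}*w)|\le C\,\mathbf 1_{\operatorname{supp}\phi_j}\,(J_{t_j}*|w|).\tag{8.2}$$

The $t_j$-neighbourhoods of the sets $\operatorname{supp}\phi_j$ lie in $O$ and have bounded overlap. So the series defining $Sw$ converges absolutely in $L^1$. Since $AB=0$, we have $ASw=0$ on all of $\mathbb R^n$. Moreover $Sw=w$ off $O$ and $Sw\in L^1(O)$. Thus $S$ can be iterated. We set
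$$v=S^{n+1}u.$$

**The uniform bound.** Fix $x_0\in O$, and put $d_0=d(x_0)$ and $\tau=4\varepsilon d_0$. If $\operatorname{supp}\phi_j$ meets $\mathbb B(x_0,d_0/2)$, then $\tau/10\le t_j\le\tau$. On $O$, the terms $\phi_jw$ sum to $w$. So (8.2) gives
$$|Sw|\le C\,J_\tau*|w|\quad\text{a.e. on }\mathbb B(x_0,d_0/2).$$
Since $(n+1)\tau=2d_0/5$, iteration gives
$$|v|\le C\,J_\tau^{*(n+1)}*|u|\quad\text{a.e. on }\mathbb B(x_0,d_0/10).$$

We have $J_1\in L^{(n+1)/n}$, so its $(n+1)$-fold convolution power is bounded, by Young's inequality. By scaling, $J_\tau^{*(n+1)}\le C\tau^{-n}\mathbf 1_{\mathbb B(0,2d_0/5)}$.

Choose $y\notin O$ with $|y-x_0|=d_0$. Then, a.e. on $\mathbb B(x_0,d_0/10)$,
$$|v|\le Cd_0^{-n}\int_{\mathbb B(y,2d_0)}|u|\le C\mathcal Mu(y)\le C\lambda.$$
Countably many such balls cover $O$. ∎
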